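\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bp{\begin{proof}}
\newcommand\ep{\end{proof}}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}

\newcommand\EE{\mathcal E}
\newcommand\KK{\mathcal K}
\newcommand\LL{\mathcal L}
\newcommand\MM{\mathcal M}
\newcommand\NN{\mathcal N}

\newcommand\cd{\operatorname{cd}}
\newcommand\gd{\operatorname{gd}}
\newcommand\wid{\operatorname{wd}}
\newcommand\image{\operatorname{im}}
\newcommand\Tor{\operatorname{Tor}}
\newcommand\sd{\mathbin{\triangle}}

\newcommand\enu[1]{\smallskip\newline\noindent{\rm(#1)}}

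\begin{document}

\title[Geometric and cohomological dimensions]{On the geometric and
cohomological dimensions of equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the geometric dimension of a countable Borel equivalence
relation equals its cohomological dimension, except possibly when these
are three and two. In particular, a relation of cohomological dimension
one is treeable. The result holds for all countable Borel groupoids, and
in that generality the exception cannot be removed.
\end{abstract}


\maketitle

\section*{Introduction}

Homological invariants of a measure preserving countable equivalence
relation $R$ can be approached from two sides. Gaboriau~\cite{Ga} works
with contractible simplicial $R$-complexes, and Sauer~\cite{S} with
projective resolutions over the ring $\C[R]$. Neshveyev and
Rustad~\cite{NR} proved that both give the same $L^2$-Betti numbers, and
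Takimoto~\cite{Ta} extended this to groupoids. These proofs go in one
direction: they turn a complex into a resolution. Here we complete the
comparison by proving the converse. An integral resolution of length $n$
exists if and only if there is an acyclic complex of dimension at most
$n$, and for $n\ne2$ the complex can be taken contractible
(Theorem~\ref{tMain}). For $n=1$ the coefficients are irrelevant, so that
$R$ is treeable exactly when the module resolved in~\cite{NR} has
projective dimension at most one (Corollary~\ref{cpmp}). The theorem needs
no measure and no finiteness assumption, and it holds for all countable
Borel groupoids.

For groups these are theorems of Eilenberg and Ganea~\cite{EG},
Stallings~\cite{St}, Swan~\cite{Sw} and Dunwoody~\cite{Du1}. The classical
argument for $n\ge2$ adapts easily, and the difficulty lies in $n=1$.
The closest earlier result is due to Ishikura~\cite{I}, who developed
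Tserunyan's version of the Stallings theorem~\cite{Ts} to show that a
bounded degree Borel graph of cohomological dimension one is Lipschitz
equivalent to an acyclic one. Both his hypothesis and his conclusion
concern the metric of a given graph, while ours concern the relation
alone. Following the strategy of Dicks and Dunwoody~\cite{DD} for groups,
we deduce the case $n=1$ from an almost stability theorem
(Proposition~\ref{pAST}). This answers a question of
Pichot~\cite[Question~1.2]{P1}, see also~\cite{P2}. It also extends a
treeability criterion of Chen, Poulin, Tao and Tserunyan~\cite{CPTT}, and
gives a new proof of the recent theorem of Chen, Tserunyan and
Tucker-Drob~\cite{CTT} on finite index extensions.

For groupoids the restriction $n\ne2$ is necessary, by the counterexample
to the Eilenberg--Ganea conjecture in~\cite{OA}. We have not been able to
decide whether it is necessary for equivalence relations.

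\bigskip

\section{Cuts and trees}\label{scuts}

Building trees from minimal cuts goes back to Gomory and Hu~\cite{GH} for
finite networks, and to Dicks and Dunwoody~\cite{DD,Du2} for infinite ones
with integer weights. We need arbitrarily small weights, so minimal cuts
may fail to exist. The main point of this section is that such a failure
forces a structure resembling hyperfiniteness.

Let $C$ be a nonempty countable set. We call its two-element subsets
pairs, and fix a weight $\omega(e)>0$ for every pair $e$. For $A\subset C$
let $\delta A$ be the set of pairs with exactly one point in $A$, and
define the capacity of $A$ by
$$
\kappa(A)=\sum_{e\in\delta A}\omega(e)\in[0,+\infty].
$$
It vanishes only for $A=\emptyset$ and $A=C$. If $0<\kappa(A)<\infty$, we
write $m(A)$ for the largest weight in $\delta A$. It is attained on
finitely many pairs, which we call the heaviest pairs of $A$.

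The subsets of $C$ form a compact metrizable space under pointwise
convergence, and $\kappa$ is lower semicontinuous. If $A_n\to A$ and the
numbers $\kappa(A_n)$ are bounded, then
\begin{equation}\label{eBL}
\kappa(A_n\sd A)=\kappa(A_n)-\kappa(A)+o(1).
\end{equation}
Indeed, $\delta(A_n\sd A)=\delta A_n\sd\delta A$, so the error is twice
the total weight of $\delta A\setminus\delta A_n$, which tends to zero by
dominated convergence. This is a simple instance of the Brezis--Lieb
lemma.

Denote by $\NN$ the family of sets $A$ with $0<\kappa(A)\le1$ such that
\begin{itemize}
\item[(a)] neither $A$ nor its complement $A^c$ is a disjoint union of two
sets of capacity less than $\kappa(A)$;
\item[(b)] $\kappa(A\setminus B)>\kappa(A)$ for every nonempty
$B\subset A$ with $\kappa(B)<m(A)$.
\end{itemize}
Condition (a) is a variant of thinness from~\cite[Chapter~II]{DD}, and
(b) serves to break ties.

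\begin{lemma}\label{lnested}
The family $\NN$ has the following properties:
\enu{i} it is nested, that is, for $A,B\in\NN$ one of the sets $A\cap B$,
$A\cap B^c$, $A^c\cap B$, $A^c\cap B^c$ is empty;
\enu{ii} any two points of $C$ are separated by only finitely many of its
members.
\end{lemma}

\bp
Suppose that all four sets in (i) are nonempty, and that
$a=\kappa(A)\le b=\kappa(B)$. As all weights are positive, counting pairs
gives
$$
\kappa(A\cap B)+\kappa(A^c\cap B^c)<a+b\ \ \hbox{and}\ \
\kappa(A\cap B^c)+\kappa(A^c\cap B)<a+b.
$$
We use only condition (a), which is symmetric under complements. Applying
it to $B$ and interchanging $A$ and $A^c$ if necessary, we may assume that
$\kappa(A\cap B)\ge b$. Then $\kappa(A^c\cap B^c)<a\le b$. Applying (a) to
$B^c$ we get $\kappa(A\cap B^c)\ge b$, whence $\kappa(A^c\cap B)<a$. Thus
$A^c$ violates (a).

\smallskip

For (ii), fix $y\ne z$ and put $\eta=\omega(\{y,z\})$. By (i), the members
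of $\NN$ containing $y$ but not $z$ form a chain. If it is infinite, it
contains a strictly monotone sequence $A_n$. Let $A$ be its limit and
$D_n=A_n\sd A$. Since $\kappa(A)\ge\eta$, by \eqref{eBL} we have
$\kappa(D_n)<\kappa(A_n)$ for large $n$. Either $A_n=A\sqcup D_n$ or
$A_n^c=A^c\sqcup D_n$, so (a) gives $\kappa(A)\ge\kappa(A_n)$ for large
$n$. Using \eqref{eBL} again we see that $\kappa(D_n)\to0$.

Hence the sequence has two terms $A'\subsetneq A''$ such that
$B=A''\setminus A'$ has capacity less than $\eta$. As $m(A'')\ge\eta$,
condition (b) gives $\kappa(A')>\kappa(A'')$. We also have
$\kappa(A')\ge\eta>\kappa(B)$, so the decomposition
$(A')^c=(A'')^c\sqcup B$ contradicts (a).
\ep

We say that a set separates two ultrafilters on $C$ if it belongs to
exactly one of them. Note that $A\sd B$ separates them if and only if
exactly one of $A$ and $B$ does. Define the width $\wid(p)$ of an
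ultrafilter $p$ as the infimum of all $t$ such that for every finite
$F\subset C$ there exists $A\in p$ with $A\cap F=\emptyset$ and
$\kappa(A)\le t$. Principal ultrafilters have infinite width. By
definition,
\begin{equation}\label{ewidth}
\hbox{if }A_n\to\emptyset\hbox{ and }\limsup_n\kappa(A_n)<\wid(p),
\hbox{ then }A_n\notin p\hbox{ for large }n.
\end{equation}

\begin{lemma}\label{lsep}
If ultrafilters $p$ and $q$ are separated by a set of capacity at most
$\min\{1,\wid(p),\wid(q)\}$, then they are separated by a member of $\NN$.
\end{lemma}

\bp
Let $\lambda$ be the infimum of the capacities of the sets separating $p$
and $q$. We first check that it is attained. If the given set does not
attain it, then $\lambda<\min\{\wid(p),\wid(q)\}$. Take a convergent
minimizing sequence $A_n\to A$. By \eqref{eBL} and \eqref{ewidth}, for
large $n$ the set $A_n\sd A$ belongs to neither $p$ nor $q$. So $A$
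separates $p$ and $q$, and $\kappa(A)\le\lambda$.

Let $\{y,z\}$ be a heaviest pair of some minimizer, with $y$ in that
minimizer, and let $\eta$ be its weight. Consider the family $\MM$ of all
minimizers $A$ with $y\in A$, $z\notin A$ and $m(A)=\eta$. It is closed.
Indeed, if $A_n\in\MM$ and $A_n\to A$, then $\kappa(A_n\sd A)$ tends to
$\lambda-\kappa(A)\le\lambda-\eta$. So for large $n$ the set $A_n\sd A$
does not separate $p$ and $q$, and hence $A$ does. The other conditions
clearly pass to the limit.

By compactness and Zorn's lemma, $\MM$ has an element $A$ that is minimal
under inclusion. It satisfies (a), since in any partition of $A$ or $A^c$
into two sets one of them separates $p$ and $q$. Suppose that
$\emptyset\ne B\subset A$, $\kappa(B)<\eta$ and
$\kappa(A\setminus B)\le\lambda$. Then $B$ separates neither $p$ from $q$
nor $y$ from $z$, and all weights in $\delta B$ are less than $\eta$. So
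$A\setminus B\in\MM$, contradicting minimality. Thus (b) holds as well.
\ep

By Lemma~\ref{lnested}, the standard construction of
Dunwoody~\cite{Du1}, see also \cite[Section~II.1]{DD}, produces a tree $T$
and a map $\nu$ from $C$ to its vertices. A vertex is a choice of one side
of every partition $\{A,A^c\}$, $A\in\NN$, such that the chosen sides
pairwise intersect and all but finitely many of them contain any given
point. The vertex $\nu(y)$ chooses the sides containing $y$. Two vertices
are adjacent if they differ on exactly one partition. This identifies the
edges of $T$ with the partitions $\{A,A^c\}$, and the two sides of an edge
are the preimages under $\nu$ of the two halves of $T$.

\medskip

Fix a vertex $v\notin\nu(C)$ of infinite degree. For every edge at $v$
take the side that is not chosen by $v$, and call these sets the branches.
They form a partition of $C$ into sets of capacity at most one. Let
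$\Omega$ be the nonempty compact space of ultrafilters containing no
branch. Every partition $\{A,A^c\}$, $A\in\NN$, has a side contained in a
branch, so no member of $\NN$ separates two elements of $\Omega$. By
Lemma~\ref{lsep} it follows that
\begin{equation}\label{ekey}
\hbox{if }A\hbox{ separates }p,q\in\Omega\hbox{ and }\kappa(A)\le1,
\hbox{ then }\kappa(A)>\min\{\wid(p),\wid(q)\}.
\end{equation}
For $Z\subset C$ put
$$
\wid_v(Z)=\sup\{\wid(p)\mid Z\in p\in\Omega\},
$$
with $\sup\emptyset=0$. By compactness of the space of all ultrafilters
containing $Z$, this number has the following description, which does not
mention ultrafilters. It is the infimum of all $t>0$ such that, for every
finite $F\subset C$, the set $Z$ is covered by finitely many branches and
finitely many sets of capacity at most $t$ that are disjoint from $F$.

\begin{lemma}\label{lvertex}
Assume that $\tau=\wid_v(C)\le1$. Then one can define, in terms of
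$\omega$ and $v$ alone, an increasing sequence of equivalence relations
$\sim_n$ on $C$ with union $C\times C$, and for every class $Z$ of every
$\sim_n$ a nonempty finite set $\Phi(Z)$ of pairs.
\end{lemma}

\bp
Call an element of $\Omega$ widest if its width is $\tau$. To see that
such elements exist, take $p_j\in\Omega$ with $\wid(p_j)\to\tau$ and let
$p$ be a cluster point of this sequence. If $\wid(p)<t<\tau$, we may
assume that $\wid(p_j)>t$ for all $j$. By the definition of width there is
$A\in p$ with $\kappa(A)\le t$ and $A\notin p_1$. But $A\in p_j$ for some
$j$, contradicting \eqref{ekey}. So $p$ is widest.

Call a set light if it belongs to no widest ultrafilter. Branches are
light, subsets and finite unions of light sets are light, and $C$ is not.
By \eqref{ekey}, a set of capacity at most $\tau$ is light as soon as it
does not belong to $p$.

For $t<\tau$ let $\LL_t$ be the family of light sets of capacity at most
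$t$. It is compact. Indeed, if $B_n\in\LL_t$ and $B_n\to B$, then
$B_n\sd B\notin p$ for large $n$ by \eqref{eBL} and \eqref{ewidth}, so
$B\notin p$. We also note that by \eqref{ekey}
\begin{equation}\label{eL}
\LL_t=\{B\mid\kappa(B)\le t,\ \wid_v(B)<\tau\}.
\end{equation}
For $l\ge1$ let $\KK_l$ consist of all unions of at most $l$ branches and
at most $l$ members of $\LL_{\tau-1/l}$. Since the branches are disjoint,
together with $\emptyset$ they form a compact family. So $\KK_l$ is a
compact family of light sets of finite capacity. Call a set $l$-small if
it is contained in a member of $\KK_l$. The $l$-small sets form a closed
family, which increases with $l$.

Every light set $Z$ is $l$-small for some $l$. Indeed, an ultrafilter $q$
containing $Z$ either contains a branch, or lies in $\Omega$ and has width
less than some $t<\tau$. In the second case $q$ contains a set of capacity
at most $t$ that is not in $p$, that is, a member of $\LL_t$. By
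compactness, finitely many such sets and branches cover $Z$.

\smallskip

Now put
$$
\EE_n=\{A\mid\kappa(A)\le\tau+1/n,\hbox{ neither }A\hbox{ nor }A^c
\hbox{ is $n$-small}\},
$$
and write $y\sim_nz$ if no member of $\EE_n$ separates $y$ and $z$. These
equivalence relations increase with $n$. Suppose that $y\not\sim_nz$ for
all $n$, and let $\eta=\omega(\{y,z\})$. Choose $A_n\in\EE_n$ separating
$y$ and $z$. Along a subsequence we have $A_n\to A$, where
$$
\eta\le\kappa(A)\le\tau\ \ \hbox{and}\ \
\limsup_n\kappa(A_n\sd A)\le\tau-\eta.
$$
Passing to complements we may assume that $A\notin p$. Then $A$ is light,
so it is $l$-small for some $l>2/\eta$. By \eqref{ewidth} we have
$A_n\sd A\in\LL_{\tau-\eta/2}$ for large $n$, and then $A_n$ is
$(l+1)$-small. For $n>l$ this contradicts $A_n\in\EE_n$. So the union of
the relations $\sim_n$ is $C\times C$.

Next we show that every class $Z$ of $\sim_n$ is light. Otherwise $Z$
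belongs to a widest ultrafilter $q$. Choose $A_j\in q$ with
$A_j\to\emptyset$ and $\kappa(A_j)\le\tau+1/n$. The sets $A_j$ are not
light, hence not $n$-small. Since $A_j^c\to C$, the sets $A_j^c$ are not
$n$-small for large $j$ either. Thus $A_j\in\EE_n$ for large $j$. But
$A_j$ meets $Z$ and eventually omits any given point of $Z$, which is
impossible.

\smallskip

It remains to define $\Phi(Z)$. Take the least $l$ such that $Z$ is
$l$-small. Among the members of $\KK_l$ containing $Z$, those of minimal
capacity form a nonempty compact family $\MM$. Its members are different
from $\emptyset$ and $C$. As $\kappa$ is constant on $\MM$, it follows from
\eqref{eBL} that $\MM$ is totally bounded in the pseudometric
$\kappa(A\sd B)$. If $\kappa(A\sd B)<\eta$, then $\delta A$ and $\delta B$
contain the same pairs of weight at least $\eta$. Hence the nonempty set
$\bigcup_{A\in\MM}\delta A$ contains only finitely many pairs of weight at
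least $\eta$, for every $\eta>0$. Let $\Phi(Z)$ consist of its pairs of
largest weight.
\ep

\bigskip

\section{Geometric and cohomological dimension}

Let $G$ be a countable Borel groupoid with unit space $X$. Thus $G$ is a
standard Borel space, the operations are Borel, and the set $G^x$ of
arrows with range $x$ is countable for every $x\in X$. The main examples
are countable Borel equivalence relations, for which $G^x$ is identified
with the class of $x$, and countable groups. We call $G$ torsion-free if
its isotropy groups are.

A $G$-space is a standard Borel space $U$ with a Borel map to $X$, whose
fibers $U_x$ are countable, and a Borel action of $G$. Both $X$ and $G$
are $G$-spaces. Maps of $G$-spaces are always Borel, fiber preserving and
equivariant. By the Lusin--Novikov theorem \cite[18.10]{K} the fibers of a
$G$-space can be enumerated in a Borel way. So fiber products $U*V$,
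spaces of finite subsets of fibers, and quotients by invariant Borel
equivalence relations on the fibers are again $G$-spaces. We shall also
use the Arsenin--Kunugui theorem \cite[18.18]{K}: a Borel subset of a
product of Polish spaces with $\sigma$-compact sections has a Borel
projection and a Borel uniformization.

A $G$-space $U$ is called discrete if the action is free and has a Borel
fundamental domain. We call $U$ proper if it admits a map $u\mapsto F(u)$
to the space of nonempty finite subsets of the fibers of $G$. Discrete
spaces are proper. By taking unions we see that a space is proper whenever
it maps to the nonempty finite subsets of the fibers of a proper space.

\begin{lemma}\label{lproper}
If $U$ is proper, then the stabilizer of every $u\in U$ is finite, and
$F(u)$ can be chosen to be a single orbit of this stabilizer. If $G$ is
torsion-free, then $U$ is discrete.
\end{lemma}

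\bp
The stabilizer acts freely on $F(u)$, so it is finite. Fix a Borel linear
order on $U$, and keep only those $g\in F(u)$ for which $g^{-1}u$ is
least. This rule is equivariant and selects one orbit. If $G$ is
torsion-free, it selects a single arrow, and the points $u$ for which this
arrow is a unit form a fundamental domain.
\ep

A $G$-tree is a $G$-space of vertices with an invariant Borel set of edges
that makes every fiber a tree. Given $G$-spaces $W$ and $K$, by an almost
equality class over $W$ we mean a $G$-space $C$ with a map $C*W\to K$ that
identifies every fiber $C_x$ with the set of all functions $W_x\to K_x$
differing from some fixed function at finitely many points. For groups
the following result is essentially the almost stability theorem
of~\cite{DD}.

\begin{proposition}\label{pAST}
Let $C$ be an almost equality class over a proper $G$-space $W$. Then $C$
embeds into the vertex space of a $G$-tree in which both the edges and the
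vertices outside $C$ form proper $G$-spaces. If $G$ is torsion-free, the
tree can be chosen to have vertex space $C$.
\end{proposition}

\bp
Two distinct elements of $C_x$ differ on a nonempty finite subset of
$W_x$, so the space of pairs in the fibers of $C$ is proper. We begin by
choosing weights. Using a Borel enumeration, take a Borel function
$\theta>0$ on the space of pairs with sum at most one on every fiber. For
$w\in W_x$ and a pair $e=\{y,z\}\subset C_x$ put
$$
\theta_w(e)=\frac1{\#F(w)}\sum_{g\in F(w)}\theta(g^{-1}e),\qquad
\omega(e)=\min\{\theta_w(e)\mid y(w)\ne z(w)\}.
$$
The minimum is over a nonempty finite set, so $\omega$ is positive, Borel
and invariant. Consider the level sets $A_{w,a}=\{y\in C_x\mid y(w)=a\}$.
Since $\sum_e\theta_w(e)\le1$, for fixed $w$ any union of the sets
$A_{w,a}$ has capacity at most one.

Apply Section~\ref{scuts} to every fiber of $C$. We get a $G$-tree $T$;
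measurability is checked at the end of the proof. Distinct points of $C_x$
are separated by a level set, so by Lemma~\ref{lsep} the map $\nu$ is
injective, and we regard $C$ as a set of vertices. Sending an edge to its
set of heaviest pairs shows that the edge space is proper. We divide the
vertices $v\notin C$ into three invariant Borel sets.

\smallskip

The vertices of finite degree form a proper space, since each of them
determines a nonempty finite set of edges.

\smallskip

Next consider vertices $v$ of infinite degree with $\wid_v(C_x)>1$. Take
$p\in\Omega$ with $\wid(p)>1$. For every $w\in W_x$ one of the sets
$A_{w,a}$ belongs to $p$, since otherwise the complements of their finite
unions would contradict \eqref{ewidth}. Denote the corresponding value $a$
by $\phi(w)$. By \eqref{ekey} it is the unique $a$ with
$\wid_v(A_{w,a})>1$, so $\phi$ does not depend on $p$.

Fix $y\in C_x$. If $\phi(w_n)\ne y(w_n)$ for infinitely many distinct
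$w_n$, then $A_{w_n,\phi(w_n)}\to\emptyset$, because every $z\in C_x$
agrees with $y$ at all but finitely many $w_n$. This again contradicts
\eqref{ewidth}. Hence $\phi\in C_x$. Sending $v$ to the first edge of the
geodesic from $v$ to $\phi$, we see that these vertices also form a proper
space.

\smallskip

To every remaining vertex $v$ we apply Lemma~\ref{lvertex}. Let $T_v$ be
the graph with vertices $(v,n,Z)$, where $n\ge1$ and $Z$ is a class of
$\sim_n$, in which $(v,n,Z)$ is joined to $(v,n+1,Z')$ when $Z\subset Z'$.
As the relations $\sim_n$ increase to $C_x\times C_x$, this is a tree. The
map $(v,n,Z)\mapsto\Phi(Z)$ shows that the new vertices, and hence the new
edges, form proper spaces. Replace $v$ by $T_v$, attaching an edge of $T$
at $v$ to the vertex $(v,n,Z)$ with the least $n$ such that $Z$ contains
all heaviest pairs of this edge. Doing this for all remaining $v$ at once,
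we obtain the required tree.

\smallskip

Assume now that $G$ is torsion-free. Then the vertices outside $C$ form a
discrete space. For every such vertex in a fundamental domain choose, in a
Borel way, an edge leading closer to $C$, and extend the choice
equivariantly. The chosen edges form a forest with exactly one point of
$C$ in each component. Contracting them gives a tree with vertex space $C$.

\smallskip

It remains to check that the objects of Section~\ref{scuts} are Borel.
They are equivariant, as their definitions involve no choices. After
enumerating the fibers, we regard subsets of $C_x$ as points of $2^\N$.
The function $\kappa$ is then Borel, and lower semicontinuous on every
fiber. The failure of (a) or (b) is the existence of a set in a
$\sigma$-compact family, so $\NN$ is Borel by the Arsenin--Kunugui
theorem. It has countable fibers by Lemma~\ref{lnested}(ii), and so $T$ is
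a $G$-tree. In the covering description of $\wid_v$ we may take $t$
rational, and once $F$, the branches and the number of the other sets are
fixed, the covers form a compact family. So $\wid_v(Z)$ is Borel in
$(v,Z)$, and by \eqref{eL} so are the families $\LL_t$. In the proof of
Lemma~\ref{lvertex} the families $\LL_t$, $\KK_l$, $\MM$ and the family of
$l$-small sets are compact, while $\EE_n$ is relatively open in a compact
family and hence $\sigma$-compact. Each of them, as well as $\sim_n$ and
$\Phi$, is defined from the preceding ones by quantifying over countable
sets and over such families. Therefore all of them are Borel.
\ep

We now define the two dimensions. Let $k$ be a nonzero commutative ring
that is either countable or equal to $\C$. For a $G$-space $U$ denote by
$k[U]$ the Borel field of free $k$-modules with bases $U_x$. Morphisms are
equivariant Borel fields of $k$-linear maps, and exactness is understood
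fiberwise. We write $k$ for the trivial module $k[X]$. A module is free if
it has the form $k[U]$ with $U$ discrete, and projective if it is the
image of an idempotent endomorphism of a free module. The cohomological
dimension $\cd_kG$ is the least length of a projective resolution of $k$.
There is always the standard free resolution, with
$$
F_n=k[\,\underbrace{G*\dots*G}_{n+1}\,]
$$
and the usual alternating sum as the differential.

As in \cite{Ga,NR,Ta}, a simplicial $G$-complex $\Sigma$ consists of a
discrete $G$-space $\Sigma^0$ and invariant Borel sets $\Sigma^n$ of
$n$-simplices, with invariantly ordered vertices, that make every fiber a
simplicial complex. It is contractible, or acyclic (over $\Z$), if all its
fibers are. The geometric dimension $\gd G$ is the least dimension of a
contractible simplicial $G$-complex. Both dimensions may be infinite. The
following theorem is our main result.

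\begin{theorem}\label{tMain}
Let $G$ be a countable Borel groupoid.
\enu{i} For every $n\ge0$, we have $\cd_\Z G\le n$ if and only if there is
an acyclic simplicial $G$-complex of dimension at most $n$. If $n\ne2$,
the complex can be chosen contractible. Consequently
$$
\gd G=\cd_\Z G,\ \ \hbox{unless}\ \ \cd_\Z G=2\ \hbox{ and }\ \gd G=3.
$$
{\rm(ii)} We have $\cd_kG\le1$ if and only if there is a $G$-tree with
proper vertex space and the orders of all finite subgroups of the isotropy
groups are invertible in $k$. In particular, a countable Borel equivalence
relation $R$ is treeable if and only if $\cd_kR\le1$.
\end{theorem}

Recall that $R$ is treeable if its classes are the connected components of
an acyclic Borel graph on $X$. For the proof we put the bound on the
cohomological dimension into a concrete form.

\begin{lemma}\label{lsplit}
Let $F_\bullet$ be a free resolution of $k$, with augmentation
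$\partial_0$. Then $\cd_kG\le n$ if and only if there is an endomorphism
$\sigma$ of $F_n$ such that
$$
\partial_n\sigma=\partial_n\ \ \hbox{and}\ \ \sigma\partial_{n+1}=0.
$$
In this case $\sigma$ is idempotent, and $\partial_n$ maps $\image\sigma$
isomorphically onto $\image\partial_n$.
\end{lemma}

\bp
Given $\sigma$, the image of $1-\sigma$ lies in
$\ker\partial_n=\image\partial_{n+1}$. So $\sigma(1-\sigma)=0$ and
$\ker\sigma=\ker\partial_n$. This proves the last assertion, and replacing
$F_n$ by $\image\sigma$ gives a projective resolution of length $n$.

For the converse, note that projective modules have the usual lifting
property. Indeed, to lift a morphism defined on $k[U]$, with $U$ discrete,
it suffices to choose preimages in a Borel way over a fundamental domain.
This is possible because the sets of preimages are $\sigma$-compact. Hence,
if $P_\bullet$ is a projective resolution of length $n$, there are chain
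maps $a\colon F_\bullet\to P_\bullet$ and $b\colon P_\bullet\to F_\bullet$
and a homotopy $h$ with $1-ba=\partial h+h\partial$ and $h_{-1}=0$. Put
$$
\sigma=1-\partial_{n+1}h_n=b_na_n+h_{n-1}\partial_n.
$$
The first expression gives $\partial_n\sigma=\partial_n$, and the second
gives $\sigma\partial_{n+1}=0$, since $P_{n+1}=0$.
\ep

\bp[Proof of Theorem~\ref{tMain}]
Observe first that if $\cd_kG<\infty$, then the orders of the finite
subgroups of the isotropy groups are invertible in $k$. Otherwise an
isotropy group contains a subgroup $H$ of prime order $\ell$ with
$k/\ell k\ne0$. The corresponding fiber of a projective resolution of
finite length is a projective resolution over $kH$, whereas
$H^{2j}(H;k)=k/\ell k$ for all $j\ge1$.

\smallskip

We start with (ii). Assume $\cd_kG\le1$, and apply Lemma~\ref{lsplit} to
the standard resolution. With $W=G*G$, we get elements
$\sigma(g,h)\in k[W_x]$, for $g,h\in G^x$, such that
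$$
\sigma(g,h)+\sigma(h,h')=\sigma(g,h')\ \ \hbox{and}\ \
\partial_1\sigma(g,h)=h-g.
$$
For $g\in G^x$ define $f_g\colon W_x\to k$ by letting $f_g(w)$, where
$w=(w_0,w_1)$, be the coefficient of $w$ in $\sigma(w_0,g)$. Then
$f_h-f_g=\sigma(g,h)$ has finite support. Let $K_x\subset k$ be the
countable set of values of the functions $f_g$, $g\in G^x$, and let $C_x$
be the set of functions $W_x\to K_x$ that differ from them at finitely
many points. This is an almost equality class over $W$. For $y\in C_x$ the
element
$$
g+\partial_1(y-f_g)\in k[G^x]
$$
does not depend on $g\in G^x$, and the sum of its coefficients is $1$. Its
support is therefore a nonempty finite set depending equivariantly on $y$.
So $C$ is proper, and Proposition~\ref{pAST} gives a $G$-tree with proper
vertex space.

Conversely, take such a tree. After subdividing the edges and orienting
them towards the midpoints, we get an exact sequence
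$0\to k[E]\to k[V]\to k\to0$ with $E$ and $V$ proper. If $U$ is proper and
$F(u)$ is chosen as in Lemma~\ref{lproper}, then $\#F(u)$ is invertible in
$k$, and
$$
u\mapsto\frac1{\#F(u)}\sum_{g\in F(u)}(u,g)
$$
splits the projection of the free module $k[U*G]$ onto $k[U]$. Hence
$\cd_kG\le1$.

For an equivalence relation $R$, a treeing is an $R$-tree with vertex
space $R$. In the other direction, an $R$-tree with proper, hence
discrete, vertex space $V$ induces a treeing of the equivalence relation
on $R\backslash V$ whose classes are the images of the fibers. A Borel
section $X\to V$ reduces $R$ to this relation, so $R$ is treeable
by \cite[Proposition~3.3]{JKL}.

\smallskip

Turning to (i), the chain complex $\Z[\Sigma^\bullet]$ of an acyclic
complex $\Sigma$ is a free resolution of $\Z$, which proves one
implication. Assume now that $\cd_\Z G\le n$. Then $G$ is torsion-free, so
proper spaces are discrete. In particular, the finite subsets of the
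fibers of a discrete space can be ordered invariantly, and we need not
keep track of orderings.

If $n=0$, then Lemma~\ref{lsplit} gives a nonzero element
$\sigma(g)\in\Z[G^x]$ that is independent of $g\in G^x$. Its support shows
that $X$ is discrete, and we take $\Sigma^0=X$. The case $n=1$ follows
from (ii).

For $n\ge2$ we follow Eilenberg and Ganea. Let $\Delta$ be the complex
whose fiber at $x$ is the full simplex on $G^x$, and let $\Sigma'$ be its
$(n-1)$-skeleton. By Lemma~\ref{lsplit} the module $P=H_{n-1}(\Sigma')$ is
isomorphic to a direct summand of $\Z[\Delta^n]$. By the Eilenberg swindle,
$$
P\oplus\Z[V]\cong\Z[V],\ \ \hbox{where}\ \ V=\Delta^n\times\N.
$$
For every $v=(s,j)\in V$ attach to $\Sigma'$ a new copy of the boundary of
an $n$-simplex, gluing one of its vertices to the first vertex of $s$. The
resulting complex $\Sigma''$ has dimension at most $n-1$, its fibers are
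$(n-2)$-connected, and $H_{n-1}(\Sigma'')\cong\Z[V]$.

By the Hurewicz theorem, the homology class corresponding to $v\in V_x$ is
represented by a simplicial map $f_v\colon S_v\to\Sigma''_x$, where $S_v$
is an oriented triangulated $(n-1)$-sphere with linearly ordered vertices.
There are countably many candidates, so we can choose $f_v$ in a Borel way
on a fundamental domain and extend equivariantly. For every $v$ attach the
simplicial mapping cone of $f_v$. That is, add the vertices of $S_v$ and
an apex $a_v$, and for every simplex $u_0<\dots<u_j$ of $S_v$ add
$$
\{a_v,u_0,\dots,u_j\}\ \ \hbox{and}\ \
\{u_0,\dots,u_i\}\cup f_v(\{u_i,\dots,u_j\}),\quad 0\le i\le j,
$$
together with their faces. We obtain a simplicial $G$-complex $\Sigma$ of
dimension at most $n$. Up to homotopy, $\Sigma_x$ results from
$\Sigma''_x$ by attaching $n$-cells along a basis of
$H_{n-1}(\Sigma''_x)$. So it is acyclic. For $n\ge3$ it is also simply
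connected, hence contractible.
\ep

\begin{remark}
A countable group is a groupoid over a point, and for it the definitions
above are the usual ones. By \cite[Theorem~1.1]{OA} there is a finitely
generated group with $\cd_\Z G=2$ and $\gd G=3$. So the exception in
Theorem~\ref{tMain}(i) does occur. The proof in~\cite{OA} relies on an
estimate that is uniform over all translates of finitely many relators. A
Borel complex provides no such uniformity, and we do not know whether
there is an equivalence relation with these dimensions.
\end{remark}

Let us return to the setting of~\cite{NR}. Assume that $R$ preserves a
probability measure $\mu$ on $X$, and require conditions on fibers to hold
only almost everywhere. Let $k$ be $\Z$ or $\C$. Denote by $k[R]$ the
convolution ring of bounded measurable functions $R\to k$ supported on
finitely many graphs of elements of the full group of $R$. For an
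$R$-space $U$ let $\Gamma(U;k)$ be the $k[R]$-module of measurable
sections of $k[U]$ modulo null sets, and put $M(X;k)=\Gamma(X;k)$. A
$k[R]$-module is called complete if it is Hausdorff and complete for the
rank norm
$$
[\xi]=\inf\{\mu(Z)\mid\chi_Z\xi=\xi\},
$$
see \cite{Th} and \cite[Section~1]{NR}. Let $d_k(R)$ be the projective
dimension of $M(X;k)$ in the category of complete modules. Part (i) below
is \cite[Theorem~2.3]{NR}, with contractibility weakened to acyclicity,
and the other two parts are its converse.

\begin{corollary}\label{cpmp}
Let $R$ be a countable Borel equivalence relation preserving a probability
measure.
\enu{i} If $\Sigma$ is an acyclic simplicial $R$-complex, then
$\Gamma(\Sigma^\bullet;k)$ is a projective resolution of $M(X;k)$ in the
category of complete modules, and
$$
\beta^{(2)}_n(\Sigma,R)=\dim_{L(R)}\Tor_n^{\C[R]}(L(R),L^\infty(X))
\ \ \hbox{for all}\ \ n\ge0.
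$$
{\rm(ii)} The least dimension of an acyclic simplicial $R$-complex is
$d_\Z(R)$. If $d_\Z(R)\ne2$, this is also the least dimension of a
contractible one.
\enu{iii} We have $d_\C(R)\le1$ if and only if $R$ is treeable on an
invariant conull Borel set.
\end{corollary}

\bp
If $U$ is discrete, then $\Gamma(U;k)$ is the completion of a projective
module of the form $\bigoplus_ik[R]\chi_{X_i}$, whose generators are the
sections forming a fundamental domain. This is \cite[Lemma~2.2(i)]{NR},
and the proof given there for $\C$ works verbatim for $\Z$. Module maps
are contractions in the rank norm. So a morphism from $\Gamma(U;k)$ to a
complete module $Q$ amounts to a choice of images $\xi_i\in\chi_{X_i}Q$ of
the generators. It follows that $\Gamma(U;k)$ is projective among complete
modules, and that each of its endomorphisms is induced by an endomorphism
of $k[U]$ defined over an invariant conull Borel set.

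By Borel uniformization, a fiberwise exact complex of the modules $k[U]$
has an exact complex of sections. This proves the first assertion in (i).
The formula then follows from Lemmas~1.3 and~1.4 and Proposition~2.1
of~\cite{NR}, exactly as in that paper.

The proof of Lemma~\ref{lsplit} applies equally in the category of
complete modules, to the sections of the standard resolution. Comparing
the two versions of the lemma, we see that $d_k(R)$ is the minimum of
$\cd_k(R|_{X'})$ over all invariant conull Borel sets $X'$. So (ii) and
(iii) follow from Theorem~\ref{tMain}.
\ep

We finish with two consequences in the Borel setting. The first was proved
in~\cite{CPTT} for finite hyperplanes; we refer to that paper for median
graphs.

\begin{corollary}
Assume that the classes of a countable Borel equivalence relation $R$ are
the components of a Borel graph, that these components are median, and
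that the partition of the edges into hyperplanes is smooth. Then $R$ is
treeable.
\end{corollary}

\bp
By smoothness we can choose an edge in every hyperplane in a Borel way, so
the $R$-space $W$ of half-spaces is proper. Identify a vertex with the
characteristic function of the set of half-spaces containing it. The
vertices then lie in an almost equality class $C$ of $\{0,1\}$-valued
functions on $W$, and the median is given by majority vote.

For $\phi\in C$ consider the vertices that differ from $\phi$ at the least
number of points. There are only finitely many of them. Otherwise, by the
sunflower lemma, there are three of them such that the three sets where
they differ from $\phi$ have equal pairwise intersections, and their
median is closer to $\phi$. Hence $C$ is proper, and
Proposition~\ref{pAST} and Theorem~\ref{tMain}(ii) apply.
\ep

That the next statement should follow from almost stability was observed,
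in the measure preserving case, by Pichot~\cite{P1}.

\begin{corollary}[\cite{CTT}, Theorem~1.2]
Let $S\subset R$ be countable Borel equivalence relations such that every
$R$-class contains finitely many $S$-classes. If $S$ is treeable, then so
is $R$.
\end{corollary}

\bp
Orient a treeing of $S$ in a Borel way, and for $S$-equivalent points $y$
and $z$ let $\gamma(y,z)$ be the signed sum of the edges of the geodesic
from $y$ to $z$. For $y\in X$ and every $S$-class $D$ in the $R$-class of
$y$, let $y_D$ be the first point of $D$ in a Borel enumeration of that
$R$-class depending on $y$. On an $R$-class consisting of $N$ classes of
$S$ put
$$
\sigma(y,z)=\frac1N\sum_D\big((y,y_D)+\gamma(y_D,z_D)-(z,z_D)\big).
$$
Then $\partial_1\sigma=\partial_1$ and $\sigma\partial_2=0$ in the
standard resolution over $\Q$. So $\cd_\Q R\le1$ by Lemma~\ref{lsplit},
and $R$ is treeable by Theorem~\ref{tMain}(ii).
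\ep

\end{document}
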